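\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\dsl}{\partial\!\!\!/}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cp}{cap}

\title{Fermionic spectral dimension of Liouville quantum gravity on both sides of the $c=1$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the Dirac operator of $2d$-Liouville quantum gravity on the torus and compute its spectral dimension. For every matter central charge $c<13$, the operator is self-adjoint and is the limit of the Dirac operators of regularized metrics. This includes the range $1<c<13$, where the surface has no area measure. For $c\leq1$ the spectrum is discrete and the spectral dimension is
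$$\frac{\sqrt{25-c}-\sqrt{1-c}}{\sqrt{25-c}-\sqrt{13-c}},$$
as the KPZ formula predicts. For $c<1$ we prove an almost sure Weyl law, whose coefficient is proportional to the Liouville area. For $1<c<13$ the spectrum is the whole real line and the spectral dimension is infinite.
\end{abstract}

\noindent{\bf Key words or phrases:} Liouville quantum gravity, $c=1$ barrier, Dirac operator, Gaussian multiplicative chaos, spectral dimension, Weyl law.

\tableofcontents

\section{Introduction}
In conformal gauge, two dimensional gravity coupled to matter of central charge $c<25$ is described by a free field $h$ on a Riemann surface. The matter enters through the rule for a conformal change of coordinates $\phi$:
\begin{equation}\label{coord}
h\mapsto h\circ\phi+Q\ln|\phi'|,\qquad c=25-6Q^2 .
\end{equation}
For $c\leq1$ one can write $Q=2/\gamma+\gamma/2$ with $\gamma\in(0,2]$, and the surface carries an area measure $e^{\gamma h}dx$. For $c>1$ the parameter $\gamma$ is not real. This is the $c=1$ barrier.

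The spectral dimension measures such a geometry through the short time behavior of its heat flow. Ambj\o rn et al.\ \cite{amb} argued that for the scalar Laplacian it equals $2$ for all $c\leq 1$. For $c<1$, Rhodes and Vargas \cite{RV} proved this for integral transforms of the heat kernel of Liouville Brownian motion \cite{GRV,Ber}. Later work gave pointwise estimates \cite{AK}, a Weyl law \cite{BW}, expansions of the heat trace \cite{BK} and the analogue for planar maps \cite{GM}. This theory needs the area measure, and it degenerates at the barrier. At $c=1$ the spectrum of the Laplacian is no longer discrete \cite{Wong}. For $c>1$ there is still a metric, with a dense set of points at infinite distance \cite{GHPR,DG,DG2}, but there is no locally finite area measure compatible with \eqref{coord} \cite{BGS}. Ding and Gwynne \cite{DG} point out that it is unclear whether this phase has any natural diffusion. To our knowledge, no continuum heat flow has been constructed in it.

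We show that spectral geometry does extend past the barrier if one works with spinors. The Dirac operator sees the metric only through a measure that scales like a length, namely $e^{\alpha h}dx$ with $\alpha=Q-\sqrt{Q^2-2}$. This exponent stays real up to $c=13$. For every $c<13$ we construct from this measure a self-adjoint operator $D$, and hence a heat flow $e^{-tD^2}$ and a unitary group $e^{itD}$ (Theorems \ref{th:sa} and \ref{th:approx}). In the spirit of \cite{RV}, we define the spectral dimension by an integral transform:
\begin{equation}\label{ds}
d_S=\inf\Big\{p>0:\ \int_0^\infty e^{-t}\,t^{p/2-1}\Tr (e^{-tD^2})\,dt<\infty\Big\}.
\end{equation}
It equals $2$ on any smooth closed surface. In Liouville quantum gravity we find $d_S=\gamma/\alpha>2$ for $c\leq 1$ and $d_S=\infty$ for $1<c<13$ (Theorem \ref{th:main}). The barrier becomes a spectral transition of one operator: the spectrum is discrete for $c\leq1$ and fills $\R$ for $c>1$.

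The exponent $\gamma/\alpha$ is the one that the KPZ formula \cite{KPZ} assigns to a fermion mass. At $c=1/2$ it equals $3$, the order of the Ising transition on random lattices \cite{BoK}. Physicists have studied it for the massive Majorana fermion \cite{IZ} and for quenched Ising models \cite{ABT}, and the Dirac spectrum of random triangulations was simulated in \cite{BBPP}. The closest rigorous works are the Weyl law of \cite{BW} and the pointwise spectral dimensions that Bertacco and Gwynne \cite{BG} computed for scalar diffusions in dimension above two. Both rest on Brownian representations, which are not available here. Related integral operators on singular measures are studied in \cite{Pul,RT} under growth conditions, which fail for $c>1$.

The main difficulty is self-adjointness for $c>1$. On a complete manifold it follows from slowly varying cutoff functions \cite{Ch}. Here the measure is singular, the points at infinity are dense, and multiplication by a cutoff does not preserve the domain. Instead we estimate the probability current of a spinor on a random covering by balls, and show that none of it escapes. The covering uses an abundance of good scales, an idea familiar from \cite{GMloc}. The Weyl law combines the block decomposition of Birman and Solomyak \cite{BS} with a renewal argument, as in Hambly's work on random fractals \cite{Ham}.

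We work on the torus with one spin structure. Our heat flow acts on spinors and is not a Markov semigroup. We make no claim for $c\geq13$.

\section{Spinors in Liouville quantum gravity}
\subsection{Reminder about smooth conformal metrics}
Let $\T=\R^2/\mathbb Z^2$. A spinor is a $\C^2$-valued function that changes sign under each of the two unit translations. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices and $\dsl=-i(\sigma_1\partial_1+\sigma_2\partial_2)$. On spinors, $\dsl$ is invertible. Its inverse is convolution with a kernel $S$, which is smooth off $\mathbb Z^2$, anticommutes with $\sigma_3$ and satisfies $S(-x)^*=S(x)$. Near the origin,
$$S(x)=S_0(x)+O(|x|),\qquad S_0(x)=\frac{i}{2\pi}\frac{\sigma\cdot x}{|x|^2},$$
with a smooth remainder. If $\dsl F=0$, one component of $F$ is holomorphic and the other antiholomorphic.

The Dirac operator of a smooth metric $w^2|dx|^2$ is unitarily equivalent to $w^{-1}\dsl$ on $L^2(w\,dx)$. It thus depends only on the measure $\nu=w\,dx$. In new coordinates, the pullback of $\nu$ is $|\phi'|$ times the new measure. Under \eqref{coord}, the pullback of $\lim\epsilon^{\alpha^2/2}e^{\alpha h_\epsilon}dx$ is $|\phi'|^{2+\alpha^2/2-\alpha Q}$ times the new one. Covariance therefore requires $\alpha Q=1+\alpha^2/2$. From now on
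\begin{equation}\label{alpha}
c<13,\qquad \alpha=Q-\sqrt{Q^2-2}\in(0,\sqrt2).
\end{equation}
We have $c\leq1$ exactly when $\alpha\leq 2-\sqrt2$.

\subsection{Gaussian multiplicative chaos}
We refer to \cite{review} for the standard facts in this subsection. Let $h$ be the mean zero free field on $\T$, with covariance $\ln\frac1{|x-y|}+O(1)$, and let $h_\epsilon$ be a smooth mollification. For $\beta\in(0,2)$, the measures $e^{\beta h_\epsilon-\beta^2\E[h_\epsilon^2]/2}dx$ converge in probability to a measure $M_\beta$. It has full support and no atoms, and its mass has moments of every order $p<4/\beta^2$. We set $\nu=M_\alpha$.

Let $\Dy_k$ be the set of dyadic squares of side $2^{-k}$. For a square $P$ of side $\ell_P$, set $a_P=\nu(P)/\ell_P$. For $1\leq p<4/\alpha^2$,
\begin{equation}\label{mom}
\E[a_P^p]\lesssim \ell_P^{2+\xi(p)},\qquad \xi(p)=p\alpha Q-\tfrac12p^2\alpha^2-2 ,
\end{equation}
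and this holds uniformly for the approximating measures. Note that $p+\xi(p)=(p-1)(2-p\alpha^2/2)$.

For local estimates we use the planar field $X$ with covariance $\ln_+(10/|x-y|)$, and we keep the same notation for its chaos. The function $k_0(x)=(1-\sqrt{|x|})_+$ is positive definite on $\R^2$. For $\ell\leq1$ we can therefore write $X=X_\ell+X^\ell$, where the two terms are independent with covariances
$$2k_0(x/10)+\int_{1/10}^{1/\ell}k_0(ux)\frac{du}u\qquad\text{and}\qquad\int_{1/\ell}^\infty k_0(ux)\frac{du}u,$$
and $X_\ell$ has independent increments in $\ell$. The following properties will be used repeatedly.
\begin{itemize}
\item[(X1)] On $B(0,5)$, $X(\ell\,\cdot)$ has the law of $X+\Omega$, where $\Omega$ is an independent centered Gaussian variable of variance $\ln(1/\ell)$.
\item[(X2)] $X^\ell$ has the law of $X^1(\cdot/\ell)$ and is independent on sets at distance $\geq\ell$. Its covariance at distance $r\leq\ell$ is $\ln(\ell/r)-2+2\sqrt{r/\ell}$. The $\alpha$-chaos $\nu^1$ of $X^1$ satisfies \eqref{mom}.
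\item[(X3)] $X_\ell$ is continuous, with variance $V_\ell=2+\ln(10/\ell)$. Its covariance at distance $r$ is $V_\ell-2\sqrt{r/\ell}$ for $r\leq\ell$, and $\ln_+(10/r)$ for $r\geq\ell$.
\item[(X4)] On a small ball, $h$, $X$ and the whole plane free field can be coupled so that their differences are continuous. Indeed, each is locally a Dirichlet free field plus a continuous function.
\end{itemize}
Constants in $\lesssim$ may be random in pathwise statements. All $\sigma$-fields are completed, so optimal constants in the inequalities below are random variables.

We record two potential estimates. Write $I_s\mu(x)=\int|x-y|^{-s}\mu(dy)$. Since $\alpha^2<2$, dyadic decomposition and \eqref{mom} give, for small $\delta_0,\theta_0>0$,
\begin{equation}\label{pot}
\E\int (I_{1+\delta_0}\nu)^{\theta_0}d\nu\lesssim\sum_k2^{-k\theta_0(1-\delta_0-\alpha^2(1+\theta_0)/2)}<\infty,
\end{equation}
again uniformly for the approximating measures. So the closed sets $E_t=\{I_{1+\delta_0}\nu\leq t\}$ exhaust $\nu$, and $\nu(B(x,r))/r\to0$ for $\nu$-a.e.\ $x$. Comparison with the nearest point of $E_t$ shows that $I_{1+\delta_0}(\ind_{E_t}\nu)\leq4t$ everywhere.

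In the plane, let $Y(A)=\sup_{|y|<2}\int_A\ln\frac8{|y-y'|}\nu(dy')$ for $A\subset B(0,2)$. If $A\subset B(0,2^{1-j})$, then $Y(A)$ is at most a constant times $(1+j)\nu(A)+\sum_{i\geq j}\max\nu(P)$, where the maximum is over the $P\in\Dy_i$ meeting $A$. By \eqref{mom}, for $1<p<4/\alpha^2$,
\begin{equation}\label{log}
\E[Y(A)^p]\lesssim(1+j)^p\,2^{-j(2+p+\xi(p))}.
\end{equation}
The same holds for $\nu^1$.

\section{The Liouville Dirac operator}
\subsection{Self-adjointness}
Let $H$ be the space of spinors in $L^2(\nu)$. For $f\in H$ set
$$Kf(x)=\int_\T S(x-y)f(y)\,\nu(dy).$$
The integral converges absolutely Lebesgue-a.e. It also does so $\nu$-a.e., because $I_1(\ind_{E_t}\nu)$ is bounded. We have $\dsl(Kf)=f\nu$ in the sense of distributions. We give $K$ its maximal domain $\{f\in H:Kf\in H\}$.

\begin{theorem}\label{th:sa}
Assume $c<13$. Almost surely, $K$ is self-adjoint and injective. Hence $D=K^{-1}$ is a self-adjoint operator on $H$.
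\end{theorem}

We call $D$ the Liouville Dirac operator. The relation $D\psi=f$ expresses the equation $\dsl\psi=f\nu$. The theorem says that no boundary condition is needed at the points at infinity.

A {\it solution} in a bounded open set $U\subset\R^2$ is a pair $(\psi,f)$ with $f\in L^2(U,\nu)$ and $\psi=F+S_0*(f\ind_U\nu)$, where $F$ is smooth and $\dsl F=0$ in $U$. The equality is required wherever the convolution converges absolutely. Solutions restrict to solutions, and $(Kf,f)$ is a solution in every small ball of $\T$. We state two lemmas, whose proofs are postponed to the next subsection.

\begin{lemma}\label{lem:interp}
Let $V$ be a compact subset of $U$. Almost surely there is $C$ such that, for all solutions in $U$ and all $t\geq1$,
\begin{equation}\label{interp}
\int_V|\psi|^2dx\leq C\Big(t\int_U|\psi|^2d\nu+\frac1t\int_U|f|^2d\nu\Big).
\end{equation}
Moreover, for some $L$, almost surely $\nu(B(x,r))\geq r^L$ for all small $r$, locally uniformly in $x$.
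\end{lemma}

Both statements survive multiplication of $\nu$ by a density bounded above and below. They therefore hold for $h$, $X$ and $X^1$ alike.

For $B=B(x,r)$, write $sB=B(x,sr)$, $v=\nu(2B)$ and $V_B=\{y:1.2r\leq|y-x|\leq1.8r\}$. We call $B$ {\it $\Lambda$-good} if
\begin{equation}\label{goodA}
\sup_{y\in2B}\int_{2B}\ln\frac{8r}{|y-y'|}\,\nu(dy')\leq\Lambda v
\end{equation}
and if, for all solutions in $2B$ and all $t\geq1$,
\begin{equation}\label{goodB}
\int_{V_B}|\psi|^2dx\leq\Lambda\Big(\frac{tr^2}v\int_{2B}|\psi|^2d\nu+\frac vt\int_{2B}|f|^2d\nu\Big).
\end{equation}
This notion is invariant under dilations and under multiplication of $\nu$ by a constant. A density whose oscillation is bounded on the logarithmic scale changes $\Lambda$ by a bounded factor.

\begin{lemma}\label{lem:good}
Almost surely there are $\Lambda,\eta>0$ such that, for all large $n$ and all $x\in\T\cap2^{-n-3}\mathbb Z^2$, at least $\eta n$ of the balls $B(x,2^{-k})$, $k\leq n$, are $\Lambda$-good.
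\end{lemma}

\noindent{\it Proof of Theorem \ref{th:sa}.} If $Kf=0$ in $H$, let $t\to\infty$ in \eqref{interp}. Then $Kf=0$ Lebesgue-a.e., so $f\nu=0$. Thus $K$ is injective.

Let $K_0$ be the restriction of $K$ to bounded spinors supported in some $E_t$. It is densely defined, and $K_0^*=K$ by Fubini's theorem. Hence $K^*\subset K$, and it suffices to prove that $K$ is symmetric. Fix $f$ in the domain and put $\psi=Kf$. We must show that $\operatorname{Im}\int\psi^*f\,d\nu=0$. We use the finite measure and the current
$$m=(1+|\psi|^2+|f|^2)\,\nu,\qquad J(\psi)=(\psi^*\sigma_1\psi,\psi^*\sigma_2\psi).$$
The current is integrable by Lemma \ref{lem:interp}. Constants below do not depend on $n$.

\medskip\noindent\emph{Step one: a covering.} By the lower bound on masses and telescoping, for $\mu\in\{\nu,m\}$,
$$\sum_{k\leq n}\ln\frac{\mu(B(x,2^{3-k}))}{\mu(B(x,2^{-3-k}))}\lesssim n .$$
So only a small fraction of the terms are large. By Lemma \ref{lem:good}, each grid point $x$ is the center of a good ball $B$, of radius between $2^{-n}$ and $\epsilon_n=2^{-\eta n/4}$, such that $\mu(8B)\lesssim\mu(B/8)$ for both measures. The balls $B/8$ cover $\T$. By Vitali's lemma we can select balls $B_i=B(x_i,r_i)$ among them that cover $\T$ and whose cores $b_i=B_i/8$ are disjoint. Number them by nonincreasing radius. Disjointness of the cores gives
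\begin{equation}\label{overlap}
\sum_{j\leq i:\ 2B_j\cap2B_i\neq\emptyset}r_j^{-1}\lesssim r_i^{-1}.
\end{equation}
Let $v_i=\nu(2B_i)$ and $a_i=v_i/r_i$. Call $i$ {\it light} if $a_i\leq1$ and {\it heavy} otherwise. The function $a^*_n(y)=\sup_{r\leq\epsilon_n}\nu(B(y,4r))/r$ tends to $0$ $\nu$-a.e., and $a_i\leq a_n^*$ on $2B_i$. Therefore
\begin{equation}\label{small}
\sum_i\min(1,a_i)\,m(2B_i)\lesssim\int\min(1,a_n^*)\,dm=:\delta_n\longrightarrow0 .
\end{equation}

Take smooth $\varphi_i$ with values in $[0,1]$, equal to $1$ on $1.4B_i$ and to $0$ off $1.6B_i$, with $|\nabla\varphi_i|\lesssim1/r_i$. Set $\chi_i=\varphi_i\prod_{j<i}(1-\varphi_j)$. These functions sum to $1$, and $|\nabla\chi_i|\lesssim1/r_i$ by \eqref{overlap}. With $\chi=\sum_{i\text{ heavy}}\chi_i$ we get
\begin{equation}\label{flux}
\sum_{i\text{ light}}\int\nabla\chi_i\cdot J(\psi)\,dx+\int\nabla\chi\cdot J(\psi)\,dx=0 .
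\end{equation}

\medskip\noindent\emph{Step two: light balls.} On a light $2B_i$, write $\psi=F_i+G_i$ with $G_i=S_0*(f\ind_{2B_i}\nu)$. Since
$$\int_{2B_i}\frac{dz}{|z-y||z-y'|}\lesssim\ln\frac{8r_i}{|y-y'|},$$
Schur's test and \eqref{goodA} give the first bound below. The second follows from it, from \eqref{goodB} with $t=1$, and from the subharmonicity of $|F_i|^2$:
\begin{equation}\label{FG}
\int_{2B_i}|G_i|^2dx\lesssim v_i\,m(2B_i),\qquad\sup_{1.6B_i}|F_i|^2\lesssim\frac{m(2B_i)}{v_i}.
\end{equation}
The field $J(F_i)$ is divergence free. Testing $\dsl G_i=f\nu$ against the smooth spinor $\chi_iF_i$ gives
$$\int\chi_iF_i^*f\,d\nu=i\int F_i^*(\sigma\cdot\nabla\chi_i)G_i\,dx.$$
Hence
$$\int\nabla\chi_i\cdot J(\psi)\,dx=2\operatorname{Im}\int\chi_iF_i^*f\,d\nu+\int\nabla\chi_i\cdot J(G_i)\,dx .$$
By \eqref{FG} and \eqref{small}, the last terms add up to $O(\delta_n)$.

The spinor $\Psi_n=\sum_{i\text{ light}}\chi_iF_i$ is bounded in $H$, because $|\Psi_n|^2\leq\sum\chi_i|F_i|^2$ and $\sum m(2B_i)\lesssim m(\T)$. For $\nu$-a.e.\ $y$ and large $n$, no heavy $2B_i$ contains $y$, and then
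$$|\psi(y)-\Psi_n(y)|\leq\int_{B(y,4\epsilon_n)}\frac{|f(y')|}{|y-y'|}\,\nu(dy')\longrightarrow0 .$$
So $\Psi_n\to\psi$ weakly in $H$. The first term of \eqref{flux} thus tends to $2\operatorname{Im}\int\psi^*f\,d\nu$.

\medskip\noindent\emph{Step three: heavy balls.} As a function of the numbers $\varphi_j\in[0,1]$, $\chi$ is affine in each variable and takes values in $[0,1]$. Hence $|\partial\chi/\partial\varphi_j|\leq1$. We bound the contribution of each $\nabla\varphi_j$ to the second term of \eqref{flux}.

If $j$ is heavy, apply \eqref{goodB} with $t=a_j$. It gives $r_j^{-1}\int_{V_{B_j}}|\psi|^2dx\lesssim m(2B_j)$, and these terms add up to $O(\delta_n)$.

If $j$ is light, let $\mathcal H_j$ be the set of heavy $i>j$ such that $2B_i$ meets $2B_j$. On $2B_j$, the derivative $\partial\chi/\partial\varphi_j$ vanishes outside $\bigcup_{i\in\mathcal H_j}2B_i$. Write $|\psi|^2\leq2|F_j|^2+2|G_j|^2$. The $G_j$ contribute $O(\delta_n)$ in total, as before. For heavy $i$ we have $r_i<v_i\lesssim\nu(b_i)$. So $F_j$ contributes at most a constant times
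$$\frac{m(2B_j)}{r_jv_j}\sum_{i\in\mathcal H_j}r_i^2\lesssim m(b_j)\,t_j,\qquad t_j=\frac1{v_j}\sum_{i\in\mathcal H_j}\frac{r_i}{r_j}\nu(b_i).$$
These cores $b_i$ are disjoint subsets of $8B_j$, so $t_j\lesssim1$. By \eqref{overlap},
$$\sum_jt_j\nu(b_j)\lesssim\sum_{i\text{ heavy}}\nu(b_i)\lesssim\delta_n .$$
Thus $\sum_jt_j\ind_{b_j}$ is uniformly bounded and tends to $0$ in $L^1(\nu)$. Since $m\ll\nu$, its integral against $m$ tends to $0$. The second term of \eqref{flux} therefore tends to $0$, which proves symmetry.\qed

\subsection{Proofs of the intermediate lemmas}
By (X4) we may work with the field $X$.

\medskip\noindent{\it Proof of Lemma \ref{lem:interp}.}

\noindent\emph{Step one: regular pieces of the measure.} For a dyadic square $P$ of side $\rho\leq1$, let
$$\cp(P)=\sup\{\mu(P):\ 0\leq\mu\leq\ind_P\nu,\ I_1\mu\leq1\}.$$
By \eqref{pot}, the same quantity for $\nu^1$ and the unit square exceeds some $c_0>0$ with probability at least $1/2$. For dyadic $\ell\leq\rho^2$, the square $P$ contains at least $1/(4\ell)$ squares of side $\ell$ at mutual distance $\geq\ell$. By (X2), outside probability $2^{-1/(4\ell)}$, the rescaled chaos of $X^\ell$ has $\cp>c_0$ on one of them. For large $A$, Gaussian concentration gives $e^{\alpha X_\ell-\alpha^2V_\ell/2}\geq\ell^A$ on $P$ outside probability $O(\ell^{A^2/C})$. Scaling back,
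$$\Pb\big(\cp(P)<c_0\ell^{A+2}\big)\lesssim_A\ell^{A^2/C}\qquad(\ell\leq\rho^2).$$
So every negative moment of $\cp(P)$ is bounded by a power of $1/\rho$. Consequently, given $q<\infty$, we can choose $L>1$ such that
$$\Xi=\sup_{P\subset B(0,2),\ \ell_P\leq1}\ell_P^L\big(1+\cp(P)^{-1}\big)$$
has a moment of order $q$. The lower bound on masses follows.

\medskip\noindent\emph{Step two: an estimate at one scale.} In this step $B_s=B(0,s)$. Let $\Gamma$ be the best constant such that all solutions in $B_3$ satisfy
$$\int_{B_1}|\psi|^2dx\leq\Gamma\Big(\frac1{\nu(B_5)}\int_{B_2}|\psi|^2d\nu+\nu(B_2)\int_{B_2}|f|^2d\nu\Big).$$
We claim that $\E[\Gamma^p]<\infty$ for some $p>2$. Write $\psi=F+G$ on $B_2$, with $G=S_0*(f\ind_{B_2}\nu)$. Norms are taken in $L^2(B_2,\nu)$. As in \eqref{FG}, $\int_{B_1}|G|^2dx\lesssim Y(B_2)\|f\|^2$.

Since $F(z)=O((2-|z|)^{-1})$, the function $(2-|z|)^L|F(z)|$ attains its maximum at some $z_0\in B_2$. Put $\rho=2-|z_0|$. Then $|F|\leq2^L|F(z_0)|$ on $B(z_0,\rho/2)$. By the gradient estimate for harmonic functions, $|F|\geq|F(z_0)|/2$ on a dyadic square $P$ of side $\gtrsim\rho$. For $\mu$ as in the definition of $\cp(P)$,
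$$\tfrac12|F(z_0)|\mu(P)\leq\int(|\psi|+|G|)\,d\mu\leq\mu(P)^{1/2}\|\psi\|+\nu(B_2)^{1/2}\|f\| .$$
Hence $\sup_{B_1}|F|\leq\rho^L|F(z_0)|\lesssim\Xi\,(\|\psi\|+\nu(B_2)^{1/2}\|f\|)$, and
$$\Gamma\lesssim\Xi^2(1+\nu(B_5))+Y(B_2)/\nu(B_2).$$
Since $4/\alpha^2>2$, the claim follows from Step one, \eqref{log} and H\"older's inequality.

\medskip\noindent\emph{Step three: stopping.} For a dyadic square $P$ of side $\ell$, let $B^P_s$ be the concentric ball of radius $s\ell$. The constant $\Gamma$ does not change when $\nu$ is multiplied by a constant. By (X1), solutions in $B_3^P$ therefore satisfy
$$\int_P|\psi|^2dx\leq\Gamma_P\Big(\frac{\ell^2}{\nu(B_5^P)}\int_{B_2^P}|\psi|^2d\nu+\nu(B_2^P)\int_{B_2^P}|f|^2d\nu\Big),$$
where $\Gamma_P$ has the law of $\Gamma$. As $p>2$, Borel--Cantelli gives $\delta>0$ such that almost surely $\Gamma_P\lesssim\ell^{\delta-1}$ for all $P$ meeting $V$.

Fix a small dyadic $\ell_0$, depending on $V$ and $U$. Among the squares of side $\ell\leq\ell_0$ that meet $V$, take the maximal ones with $\nu(B_2^P)\leq\ell/t$. They cover Lebesgue-a.e.\ point of $V$. Each satisfies $\nu(B_5^P)\gtrsim\ell/t$. If $\ell<\ell_0$, this holds because its parent was not selected. If $\ell=\ell_0$, it holds because $t\geq1$ and there are finitely many such squares. Thus
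$$\int_P|\psi|^2dx\lesssim\ell^\delta\int_{B_2^P}\big(t|\psi|^2+t^{-1}|f|^2\big)\,d\nu .$$
For each $\ell$, the balls $B_2^P$ have bounded overlap. Summing over $P$ and $\ell$ gives \eqref{interp}.\qed

\medskip\noindent{\it Proof of Lemma \ref{lem:good}.} Fix $x$ and let $r_k=2^{-k}$. Let $\nu_k$ be the chaos of $X^{r_k}(x+r_k\,\cdot)$, which has the law of $\nu^1$. For $j\geq0$ let $A_j=\{2^{-j}<|z|<2^{1-j}\}$. Choose $\delta>0$ and $b$ with $4<b<2^{4-\alpha^2-2\delta}$.

Let $\mathcal E_{k,j}$ be the event that $Y(A_j)$, computed for $\nu_k$, exceeds $\Lambda_02^{-\delta j}$. We enlarge $\mathcal E_{k,0}$ to include two more cases: $\nu_k(A_0)<1/\Lambda_0$, or \eqref{interp} fails for $\nu_k$ with $U=A_0$, $V=V_{B(0,1)}$ and $C=\Lambda_0$. By \eqref{log} with $p=2$ and Lemma \ref{lem:interp}, we can fix $\Lambda_0$ such that
$$\sum_{j\geq0}\Pb(\mathcal E_{k,j})\,b^{j+2}\leq\tfrac14 .$$
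Call $k$ {\it clean} if no $\mathcal E_{k,j}$ occurs. The unit ball is then good for $\nu_k$, with a deterministic constant.

The event $\mathcal E_{k,j}$ depends only on $X^{r_k}$ outside $B(x,r_{k+j})$. By (X2) and the independence of increments, it is independent of the family of all $\mathcal E_{k',j'}$ with $k'\geq k+j+2$. Explore the scales starting from $k=1$. From a clean $k$ move to $k+1$. Otherwise move to $k+j+2$, where $j$ is the first index for which $\mathcal E_{k,j}$ occurs. Stop on passing $n$.

The probability of a given itinerary is at most the product of the $\Pb(\mathcal E_{k,j})$ over its unclean steps. Give every step the weight $b^{\text{length}}$, and every clean step the further weight $1/(4b)$. The total length is at least $n$, so
$$\Pb(\text{at most }3\eta n\text{ clean scales }k\leq n)\leq b^{-n}(4b)^{3\eta n}\sum_{N\geq0}\big(\tfrac14+\tfrac14\big)^N .$$
For small $\eta$ this is $O(b_1^{-n})$ with $b_1>4$.

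It remains to control the coarse field. Let $\omega_i$ be the $\frac15$-H\"older seminorm on $B(0,2)$ of $(X_{r_i}-X_{r_{i-1}})(x+r_i\,\cdot)$, and let $\omega_0$ be that of $X_1(x+\cdot)$. These variables are independent and have uniformly Gaussian tails. The oscillation of $X_{r_k}$ on $B(x,2r_k)$ is $\lesssim\sum_{i\leq k}2^{-(k-i)/5}\omega_i$. So the sum of these oscillations over $k\leq n$ is at most $Cn$, outside probability $5^{-n}$. In that case at most $\eta n$ of them exceed $C/\eta$. At each remaining clean scale, $B(x,r_k)$ is good for $\nu$, with a deterministic constant. There are $O(4^n)$ grid points, and Borel--Cantelli concludes.\qed

\subsection{Cutoff approximations}
Let $w_\epsilon=e^{\alpha h_\epsilon-\alpha^2\E[h_\epsilon^2]/2}$ and $\nu_\epsilon=w_\epsilon dx$. Let $D_\epsilon=w_\epsilon^{-1}\dsl$ be the Dirac operator of the smooth metric $w_\epsilon^2|dx|^2$.

\begin{theorem}\label{th:approx}
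Assume $c<13$. For all continuous spinors $u,v$ and every bounded continuous function $\Phi$ on $\R$,
$$\int v^*\Phi(D_\epsilon)u\,d\nu_\epsilon\longrightarrow\int v^*\Phi(D)u\,d\nu\qquad\text{in probability as }\epsilon\to0.$$
\end{theorem}

\noindent{\it Proof.} We have $\nu_\epsilon\to\nu$ in probability, and the integral in \eqref{pot} is tight along $\nu_\epsilon$. So it suffices to treat a deterministic sequence of smooth positive measures $\nu_n\to\nu$, along which this integral is bounded, with $\nu$ satisfying the conclusion of Theorem \ref{th:sa}. By the continuity theorem for Stieltjes transforms, we may take $\Phi(\lambda)=(\lambda-z)^{-1}$ with $z\notin\R$.

Let $\psi_n=(D_n-z)^{-1}u$ and $f_n=u+z\psi_n$, so that $\psi_n=S*(f_n\nu_n)$. The norms of $\psi_n$ in $L^2(\nu_n)$ are bounded. Along a subsequence, $\psi_n\nu_n\to\psi\nu$ weakly for some $\psi\in H$. Put $f=u+z\psi$.

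Let $\mu_n$ be the restriction of $\nu_n$ to $\{I_{1+\delta_0}\nu_n\leq t\}$. It misses a mass $O(t^{-\theta_0})$. Along a further subsequence, $\mu_n\to g_t\nu$ with $0\leq g_t\leq1$ and $\int(1-g_t)d\nu\lesssim t^{-\theta_0}$. Since $I_{1+\delta_0}\mu_n\leq4t$, the functions $S*(v\mu_n)$ are equicontinuous and converge uniformly. Hence
$$\int v^*\psi_n\,d\mu_n=\int\big(S*(v\mu_n)\big)^*f_n\,d\nu_n\longrightarrow\int v^*(Kf)\,g_t\,d\nu .$$
The left side is within $O(\|v\|_\infty t^{-\theta_0/2})$ of $\int v^*\psi_nd\nu_n$. As $v$ is arbitrary, $\int|\psi-g_tKf|\,d\nu\lesssim t^{-\theta_0/2}$. Letting $t\to\infty$ gives $\psi=Kf$. Thus $\psi$ is in the domain of $D$ and $(D-z)\psi=u$. By self-adjointness, this determines $\psi$.\qed

\section{Spectral dimension}
For $c\leq1$ put
$$\gamma=Q-\sqrt{Q^2-4},\qquad d=\frac\gamma\alpha=\frac{\sqrt{25-c}-\sqrt{1-c}}{\sqrt{25-c}-\sqrt{13-c}}\in(2,4).$$
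This is the smaller zero of $\xi$.

\begin{theorem}\label{th:main}
The following statements hold almost surely.
\begin{enumerate}
\item If $c<1$, the spectrum of $D$ is discrete and $d_S=d$. There is a deterministic $C_c\in(0,\infty)$ such that the number $N(\lambda)$ of eigenvalues in $(-\lambda,\lambda)$ satisfies
$$N(\lambda)\sim C_c\,M_\gamma(\T)\,\lambda^d\qquad(\lambda\to\infty).$$
If $(\psi_n)$ is an orthonormal eigenbasis, ordered by the modulus of the eigenvalues, then $\frac1N\sum_{n\leq N}|\psi_n|^2\nu\to M_\gamma/M_\gamma(\T)$ weakly.
\item If $c=1$, the spectrum of $D$ is discrete and $d_S=d=2+\sqrt2$.
\item If $1<c<13$, the spectrum of $D$ is $\R$. In particular $\Tr e^{-tD^2}=\infty$ for all $t>0$, and $d_S=\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
The value of $d$ is $(5+\sqrt{13})/3$ for pure gravity and $3$ at $c=1/2$. It tends to $2$ as $c\to-\infty$. For $c<1$, the Weyl law gives $\Tr e^{-tD^2}\sim\Gamma(1+d/2)\,C_cM_\gamma(\T)\,t^{-d/2}$. The parameter $\gamma$ plays no role in the definition of $D$, yet the high energy eigenspinors reconstruct the area measure $M_\gamma$.
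\end{remark}

Write $s_j(T)$ for the singular values of an operator and $\|T\|_p$ for its Schatten norm. We use the basic inequalities of \cite{Sim}. The integral in \eqref{ds} is a multiple of $\Tr(1+D^2)^{-p/2}$, so it is finite exactly when $\|K\|_p<\infty$.

\subsection{Dyadic decomposition}
Set $A_k(p)=\sum_{P\in\Dy_k}a_P^p$.

\begin{lemma}\label{lem:dyadic}
For $2\leq p<4$, with deterministic constants,
$$\limsup_kA_k(p)\lesssim\|K\|_p^p\lesssim\sum_{k\geq0}A_k(p).$$
The upper bound also holds for the kernel $S_0$ and the chaos of $X$ on $[0,1]^2$.
\end{lemma}

\noindent{\it Proof.} Let $Uf=(\ell_P^{-1/2}\int_Pf\,d\nu)_P$, indexed by all dyadic squares. For a smooth spinor $u$, let $u_P$ be its Lebesgue mean on $P$. Let $P'$ be the parent of $P$, with $u_{P'}=0$ for the root. Then
$$\int u^*f\,d\nu=\sum_P(u_P-u_{P'})^*\int_Pf\,d\nu$$
and
$$\sum_P\ell_P|u_P-u_{P'}|^2\lesssim\int|u|^2+\iint\frac{|u(x)-u(y)|^2}{|x-y|^3}\lesssim\|u\|^2_{H^{1/2}} .$$
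Hence $\|f\nu\|_{H^{-1/2}}\lesssim\|Uf\|$. Since $\dsl^{-1}$ maps $H^{-1/2}$ to $H^{1/2}$, we get $|\langle g,Kf\rangle|\lesssim\|Uf\|\|Ug\|$ on the domain of $K_0$. So $\|K\|_p\lesssim\|UU^*\|_p$.

The matrix $UU^*$ equals $T_0+\sum_{j\geq1}(T_j+T_j^*)$. Here $T_j$ has entry $2^{-j/2}a_P$ at $(P,R)$ when $P$ is a $j$-th generation descendant of $R$, and zero otherwise. Its columns are orthogonal, so H\"older's inequality gives
$$\|T_j\|_p^p=2^{-jp/2}\sum_R\Big(\sum_Pa_P^2\Big)^{p/2}\leq2^{j(p/2-2)}\sum_kA_k(p),$$
where the inner sum is over these descendants. Summing the norms over $j$ proves the upper bound. For $S_0$, rescale the square into a small square of $\T$. The bounded kernel $S-S_0$ adds a Hilbert--Schmidt operator of norm $\lesssim A_0(p)^{1/p}$.

For the lower bound, let $K_P=\ind_PK\ind_P$ with $P$ small. The operator $\sum_{a=1,2}\sigma_a[x_a,K_P]$ has norm $\lesssim\ell_P\|K_P\|$, and its kernel is $i/(2\pi)+O(\ell_P^2)$. Testing on constants gives $a_P\lesssim\|K_P\|$. Finally $\sum_{P\in\Dy_k}\|K_P\|^p\leq\|K\|_p^p$.\qed

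\medskip For the field $X$ on $[0,1]^2$, set
$$\ell=2^{-k},\qquad\bar A_k(p)=\E[A_k(p)\mid X_\ell],\qquad M_{\beta,\ell}=\int_{[0,1]^2}e^{\beta X_\ell-\beta^2V_\ell/2}dx.$$

\begin{lemma}\label{lem:A}
Assume $c\leq1$, $2\leq p\leq4$ and $1<\theta\leq2$. Then
\begin{equation}\label{Abar}
\bar A_k(p)\lesssim\ell^{\xi(p)}M_{p\alpha,\ell},\qquad\|A_k(p)-\bar A_k(p)\|_{L^\theta(\Pb)}\lesssim\ell^{\xi(p\theta)/\theta}.
\end{equation}
Almost surely, $\bar A_k(p)\geq\ell^{\xi(p)+o(1)}M_{p\alpha,\ell}$.
\end{lemma}

\noindent{\it Proof.} Here $\alpha^2<1/2$, so $\prod_{i<j\leq4}|x_i-x_j|^{-\alpha^2}$ is square integrable on $([0,1]^2)^4$. By Cauchy--Schwarz, for deterministic $g\geq0$ on the unit square,
$$\Big\|\int g\,d\nu^1\Big\|_{L^4(\Pb)}\lesssim\|g\|_{L^2}\leq\|g\|_{L^p}.$$
Put $g_\ell=e^{\alpha X_\ell-\alpha^2V_\ell/2}$. By (X2), $\E[a_P^p\mid X_\ell]\lesssim\ell^{p-2}\int_Pg_\ell^p$, and summing over $P$ gives the first bound.

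Conversely, Jensen's inequality gives $\E[a_P^p\mid X_\ell]\geq\ell^p\min_Pg_\ell^p$. By (X3), almost surely the oscillation of $X_\ell$ on every $P\in\Dy_k$ is $O(\sqrt k)$. This gives the lower bound.

Given $X_\ell$, the $a_P$ split into four families of independent variables. The von Bahr--Esseen inequality \cite{BE} states that $\E|\sum\zeta_i|^\theta\leq2\sum\E|\zeta_i|^\theta$ for independent centered variables. With \eqref{mom}, it gives the second bound.\qed

\subsection{Standard phase}
We prove the first part of Theorem \ref{th:main}. For a compact operator $T$, set
$$Z_T(\lambda)=\sum_j(\lambda s_j(T)-1)_+=\max_{n\geq0}\Big(\lambda\sum_{j\leq n}s_j(T)-n\Big).$$
The maximum is attained at $N_T(\lambda)=\#\{j:s_j(T)>1/\lambda\}$. Both $Z_T(\lambda)$ and $N_T(\lambda)$ are at most $\lambda^p\|T\|_p^p$ for $p\geq1$. By Ky Fan's inequalities, $Z_T$ decreases when $T$ is replaced by its diagonal blocks, and
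\begin{equation}\label{pert}
Z_T(\lambda)-Z_{T'}(\lambda)\leq\lambda N_T(\lambda)^{1/2}\|T-T'\|_2 .
\end{equation}
In the first three steps, $K$ is the operator with kernel $S_0$ for the chaos of $X$ on $[0,1]^2$. We write $Z(\lambda)=Z_K(\lambda)$ and $Z(P,\lambda)=Z_{K_P}(\lambda)$.

\medskip\noindent\emph{Step one: a priori bounds.} Since $\gamma<2$, we can fix $\theta\in(1,2)$ and $p_0\in(d,2d-2)$ such that $p_0\theta<\min(4,2/\alpha)$. The function $\xi$ is positive and increasing on $(d,2/\alpha]$. For $p\in(d,p_0]$, the martingale $M_{p\alpha,\ell}$ is bounded in $L^\theta$. Lemmas \ref{lem:dyadic} and \ref{lem:A} then give
\begin{equation}\label{apriori}
\E\|K\|_p^{p\theta}<\infty\qquad(d<p\leq p_0).
\end{equation}
Integrating $|x-y|^{-2-\alpha^2}$ over pairs of points in different squares of $\Dy_n$, and using $\alpha<1$, we find
\begin{equation}\label{HS}
\E\Big\|K-\sum_{P\in\Dy_n}K_P\Big\|_2^2\lesssim2^n .
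\end{equation}
Hence $e_n(\lambda)=Z(\lambda)-\sum_{P\in\Dy_n}Z(P,\lambda)$ is nonnegative and, by \eqref{pert},
\begin{equation}\label{err}
\E[e_n(\lambda)]\lesssim2^{n/2}\lambda^{1+p/2},\qquad\text{where }1+p/2<d .
\end{equation}

\medskip\noindent\emph{Step two: the mean.} Let $z(\lambda)=\E Z(\lambda)$ and $u(t)=e^{-dt}z(e^t)$. By (X1), for $P\in\Dy_1$ the operator $K_P$ is unitarily equivalent to $w$ times a copy of $K$. Here $w$ is lognormal, independent of the copy, and $4\E[w^p]=2^{-\xi(p)}$. Therefore
$$z(\lambda)=4\E[z(\lambda w)]+\E[e_1(\lambda)].$$
Since $\xi(d)=0$, this reads $u(t)=\E[u(t-\zeta)]+e(t)$. The variable $\zeta$ is Gaussian with mean $\xi'(d)\ln2>0$, and $e(t)=e^{-dt}\E[e_1(e^t)]\geq0$.

The function $e$ is continuous. It decays exponentially at $+\infty$ by \eqref{err}, and at $-\infty$ because $z(\lambda)\lesssim\lambda^p$. After $n$ iterations of the equation, the remainder is $\lesssim e^{(p-d)t}2^{-n\xi(p)}$, which tends to $0$. So
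$$u(t)=\sum_{n\geq0}\E[e(t-\zeta_1-\dots-\zeta_n)]$$
with independent copies $\zeta_i$ of $\zeta$. By the renewal theorem on the line \cite[Section XI.9]{Fel}, $u$ is bounded and $u(t)\to u_\infty=\int e\,/\,\E\zeta$ as $t\to+\infty$. Since $u\not\equiv0$, we have $e\not\equiv0$, and so $u_\infty>0$.

\medskip\noindent\emph{Step three: a law of large numbers.} We show that almost surely
\begin{equation}\label{LLN}
\lambda^{-d}Z(\lambda)\longrightarrow u_\infty M_\gamma([0,1]^2).
\end{equation}
Let $\epsilon,\delta>0$ be small. Put $n=\lfloor\delta\log_2\lambda\rfloor$, $s=2^{-n}$ and $\ell=s^{1-\epsilon}$. Let $X'$ be an independent centered field with covariance $2\sqrt{2s/\ell}\,k_0(x/2s)$. On each $P\in\Dy_n$, with center $x_P$, replace $X$ by
$$\hat X=X_\ell(x_P)+X^\ell+X',$$
and let $\hat Z(P,\lambda)$ be the resulting functional. On $P$, the field $\hat X-X$ is distributed as $(s/\ell)^{1/4}$ times a fixed continuous Gaussian field, rescaled to $P$. By Borel--Cantelli, the density of the new chaos with respect to the old one tends to $1$ uniformly, almost surely. Singular values are monotone in the measure. So for each $\rho>1$ and all large $\lambda$,
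\begin{equation}\label{sandwich}
Z(\lambda/\rho)-e_n(\lambda/\rho)\leq\sum_P\hat Z(P,\lambda)\leq Z(\rho\lambda).
\end{equation}

The field $X'$ cancels the square root in (X2). After rescaling $P$ to the unit square, $X^\ell+X'$ has the law of $X+\Omega$. Here $\Omega$ is an independent Gaussian variable of variance $\tau$, where $V_\ell+\tau=\ln(1/s)+2\sqrt{2s/\ell}$. Thus $\hat Z(P,\lambda)$ has, given $X_\ell$, the law of $Z(\lambda W_P)$ for an independent copy of $Z$, with
$$W_P=s\exp\big(\alpha X_\ell(x_P)+\alpha\Omega-\tfrac12\alpha^2(V_\ell+\tau)\big).$$
Consequently $\lambda^{-d}\E[\hat Z(P,\lambda)\mid X_\ell]=\E[W_P^d\,u(\ln(\lambda W_P))\mid X_\ell]$. The relation $\xi(d)=0$ gives
$$\E[W_P^d\mid X_\ell]=(1+o(1))\,s^2e^{\gamma X_\ell(x_P)-\gamma^2V_\ell/2}.$$
Almost surely $\min X_\ell\geq-3\ln(1/\ell)$ for large $n$. Under the weight $W_P^d$, the variable $\Omega$ has mean $\gamma\tau$ and variance $\tau\leq\ln(1/s)$. So, if $\delta$ is small, $\lambda W_P\to\infty$ in weighted conditional probability, uniformly in $P$. By Step two and the convergence of the martingale $M_{\gamma,\ell}$,
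$$\lambda^{-d}\sum_P\E[\hat Z(P,\lambda)\mid X_\ell]\longrightarrow u_\infty M_\gamma([0,1]^2)\qquad\text{a.s.}$$

Given $X_\ell$, the $\hat Z(P,\lambda)$ split into $O((\ell/s)^2)$ families of independent variables. By \eqref{apriori}, $\E[\hat Z(P,\lambda)^\theta]\lesssim\lambda^{p\theta}s^{2+\xi(p\theta)}$. The von Bahr--Esseen inequality gives
$$\lambda^{-d}\Big\|\sum_P\big(\hat Z(P,\lambda)-\E[\hat Z(P,\lambda)\mid X_\ell]\big)\Big\|_{L^\theta(\Pb)}\lesssim\lambda^{p-d}\,s^{\xi(d\theta)/\theta-2\epsilon}.$$
Choose $\epsilon$ and $\delta$ small, then $p$ close to $d$. This bound, and $\lambda^{-d}$ times the bound \eqref{err}, are then negative powers of $\lambda$. Apply Borel--Cantelli along the powers of $\rho$, use \eqref{sandwich} and the monotonicity of $Z$, and let $\rho\downarrow1$. This proves \eqref{LLN}. By (X1), the analogous limit holds for every dyadic square.

\medskip\noindent\emph{Step four: back to the torus.} For continuous real $g$, the operator associated with $e^g\nu$ is unitarily equivalent to $K^g=e^{g/2}Ke^{g/2}$. By Lemma \ref{lem:dyadic} and (X4), $\|K^g\|_p<\infty$ for all $p>d$. By \eqref{pert}, a Hilbert--Schmidt perturbation changes $Z_{K^g}(\lambda)$ by $o(\lambda^d)$. The bound \eqref{HS} also holds on $\T$. We may therefore keep only the diagonal blocks of a fixed generation $n$, and replace $S$ by $S_0$ in them.

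On each block, (X4) writes the measure as a continuous density times the chaos of $X$. Bound this density by its extreme values, apply \eqref{LLN}, and let $n\to\infty$. Since $d\alpha=\gamma$, we obtain, almost surely for all $g$,
$$\lambda^{-d}Z_{K^g}(\lambda)\longrightarrow C\int e^{dg}\,dM_\gamma .$$
The constant $C>0$ is deterministic. It differs from $u_\infty$ only through the normalizing variances of the two stationary fields. Now $Z_T(\lambda)=\lambda\int_0^\lambda N_T(t)t^{-2}dt$, and $N_T$ is monotone. Hence
\begin{equation}\label{weylg}
N_{K^g}(\lambda)\sim(d-1)\,C\lambda^d\int e^{dg}\,dM_\gamma .
\end{equation}
For $g=0$ this is the Weyl law, and it implies $d_S=d$.

Finally, let $\mu_N=\frac1N\sum_{n\leq N}|\psi_n|^2\nu$ and $\bar M=M_\gamma/M_\gamma(\T)$. The matrix of the form $K^g$ on the vectors $e^{-g/2}\psi_n$, $n\leq N$, has determinant of modulus $\prod_{n\leq N}s_n(K)$. This is at most $\prod_{n\leq N}s_n(K^g)$ times the Gram determinant of these vectors, which is at most $(\int e^{-g}d\mu_N)^N$. By \eqref{weylg}, every limit point $\mu$ of $(\mu_N)$ satisfies
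$$\int e^{-g}d\mu\geq\Big(\int e^{dg}d\bar M\Big)^{-1/d}.$$
Replace $g$ by $tg$ and let $t\to0$ from both sides. We get $\int g\,d\mu=\int g\,d\bar M$, so $\mu=\bar M$.\qed

\subsection{Critical phase}
Here $Q=2$, $d=2/\alpha$ and $\xi(p)=-(2-p\alpha)^2/2$. By Lemma \ref{lem:dyadic} and (X4), it suffices to prove two facts for the field $X$. Almost surely, $A_k(p)\to\infty$ for $2\leq p<d$, and $\sum_kA_k(p)<\infty$ for $d<p<4$.

Let $p<d$. Then $M_{p\alpha,\ell}$ has a positive limit. Also $\xi(p\theta)/\theta>\xi(p)$ for $\theta$ slightly above $1$, because $p\xi'(p)-\xi(p)=2-p^2\alpha^2/2>0$. Lemma \ref{lem:A} and Borel--Cantelli give $A_k(p)\geq\ell^{\xi(p)+o(1)}\to\infty$.

Let $p>d$, and put $\beta=p\alpha/2>1$. Consider the branching random walk $(\mathcal B_P)$ on dyadic squares, with independent centered Gaussian steps of variance $\ln2$. The positions $-2(\mathcal B_P-2k\ln2)$, $P\in\Dy_k$, are in the boundary case of Hu and Shi. Their result \cite[Theorem 1.6]{HS} states that, for $0<r<1/\beta$,
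$$\E\Big[\Big(\sum_{P\in\Dy_k}e^{2\beta(\mathcal B_P-2k\ln2)}\Big)^r\Big]=k^{-3r\beta/2+o(1)} .$$
By (X3), the covariance of $X_\ell$ dominates that of the walk at generation $k$. Apply Jensen's inequality, then \eqref{Abar}, then Kahane's comparison inequality \cite{review} for the concave function $x^r$. This gives
$$\E[A_k(p)^r]\lesssim\E\big[(\ell^{\xi(p)}M_{p\alpha,\ell})^r\big]\leq k^{-3r\beta/2+o(1)} .$$
For $r\in(\frac2{3\beta},\frac1\beta)$ this is summable. So $\sum_kA_k(p)^r<\infty$ almost surely, and hence $\sum_kA_k(p)<\infty$.\qed

\subsection{Supercritical phase}
Now $\sqrt2<Q<2$. We construct approximate eigenvectors near a $Q$-thick point, where the measure is recurrent under scaling.

Fix $\epsilon>0$. For a locally finite measure $\mu$ in the plane, a {\it test spinor} is a bounded $f$ with compact support, nonzero in $L^2(\mu)$, such that $I_1(|f|\mu)$ is bounded. Let $I$ be an interval whose closure is compact in $(0,\infty)$. We say that $\mu$ has property $\mathcal P(I)$ at $0$ if there are test spinors $f_n$, with supports shrinking to $\{0\}$, and numbers $\kappa_n\in I$ such that
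$$\limsup_n\frac{\|S_0*(f_n\mu)-\kappa_nf_n\|_{L^2(B,\mu)}}{\kappa_n\|f_n\|_{L^2(\mu)}}\leq\epsilon ,$$
where $B$ is a ball centered at $0$. If $\mu$ has no atom at $0$, then $\|f_n\|_{L^1}=o(\|f_n\|_{L^2})$. The property then does not depend on $B$, and it is unchanged if a bounded kernel is added to $S_0$. If $w$ is continuous and positive, replacing $f_n$ by $f_n/w$ shows that $\mu$ has $\mathcal P(I)$ exactly when $w\mu$ has $\mathcal P(w(0)I)$.

Let $h^0$ be the whole plane free field with zero mean on the unit circle, and let
$$\nu^*=|x|^{-\alpha Q}\lim_{r\to0}r^{\alpha^2/2}e^{\alpha h^0_r}dx ,$$
where $h^0_r$ denotes circle averages. The mean density of $\nu^*$ is $|x|^{-1-\alpha^2/2}$ in the unit disc and $|x|^{-1+\alpha^2/2}$ outside. As $\alpha^2<2$, the integral $\int(1+|x|)^{-2}d\nu^*$ is almost surely finite.

\medskip\noindent\emph{Step one: one approximate eigenvector.} Let $\mathcal A$ be the event that some $\kappa>0$ and some test spinor $f$ supported in the unit disc satisfy
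$$\|S_0*(f\nu^*)-\kappa f\|_{L^2(\R^2,\nu^*)}<\epsilon\kappa\|f\|_{L^2(\nu^*)} .$$
This event is invariant under multiplication of $\nu^*$ by a constant. We claim that $\Pb(\mathcal A)>0$.

By \eqref{pot}, the disc contains a compact set $E$ of positive mass with $I_1(\ind_E\nu^*)$ bounded. On $L^2(E,\nu^*)$, the kernel $S_0$ defines a nonzero bounded self-adjoint operator, which anticommutes with $\sigma_3$. It therefore has a spectral value $\kappa>0$. So some bounded $f$ supported in $E$ satisfies the required inequality with the left norm restricted to $E$.

The function $\psi=S_0*(f\nu^*)$ is $O((1+|x|)^{-1})$, so it lies in $L^2(\nu^*)$. Take $g\leq0$ in $C_c^\infty$, vanishing on $E$, such that $\int_{E^c}|\psi|^2e^{\alpha g}d\nu^*$ is small. Then $e^{\alpha g}\nu^*$ belongs to $\mathcal A$. We may take $g$ from a fixed countable family, so one deterministic $g$ works with positive probability. The claim follows from the Cameron--Martin theorem.

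\medskip\noindent\emph{Step two: recurrence.} Let $\Omega_n=h^0_{e^{-n}}(0)$. The fields $h^0(e^{-n}\cdot)-\Omega_n$ form a stationary mixing sequence, and $\Omega_n$ is a Birkhoff sum of centered increments. Let $\nu^*_n$ be the corresponding measures. Since $\alpha Q=1+\alpha^2/2$, dilation by $e^n$ turns the operator of $\nu^*$ into $e^{\alpha\Omega_n}$ times the operator of $\nu_n^*$.

Shrink $\mathcal A$ so that $\kappa$ lies in a fixed compact subset of $(0,\infty)$, keeping positive probability. Atkinson's theorem \cite{Atk} states that an integrable centered cocycle over an ergodic system is recurrent. Thus, almost surely on $\mathcal A$, there are infinitely many $n$ with $\nu_n^*\in\mathcal A$ and $|\Omega_n|\leq1$. Hence $\nu^*$ has $\mathcal P(I_0)$ with positive probability, for some $I_0$.

\medskip\noindent\emph{Step three: a zero--one law.} The event $\mathcal P(I)$ depends only on the germ of $h^0$ at $0$. This $\sigma$-field is trivial \cite[Section 7]{DMS}, so the event has probability $0$ or $1$. Adding to $h^0$ a smooth function supported in the unit disc and constant near $0$ shows that this probability is the same for all dilates of $I$. If $I$ is open, finitely many of its dilates cover $I_0$. Passing to a subsequence of $(\kappa_n)$ in Step two, one of these dilates has positive probability. So almost surely $\nu^*$ has $\mathcal P(I)$ for every open $I$ and every $\epsilon>0$.

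As $Q<2$, we can sample a point $x\in\T$ from $M_Q$. By Girsanov's theorem and (X4), under the weighted law $\nu$ is, near $x$, a continuous positive multiple of a translate of $\nu^*$. Hence almost surely there is a point at which $\nu$ has $\mathcal P(I)$ for all open $I$ and all $\epsilon$. The corresponding $f_n$ are in the domain of $K$, and
$$\|(K-\kappa_n)f_n\|\leq(\epsilon+o(1))\,\kappa_n\|f_n\|.$$
The spectrum of $K$ is closed, so it contains $(0,\infty)$. It is symmetric because $K$ anticommutes with $\sigma_3$. Thus $K$ and $D$ have spectrum $\R$. This completes the proof of Theorem \ref{th:main}.\qed

\end{document}
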